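# Random convex polyhedra have no net, and the fewest-nets number is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Dürer's unfolding conjecture fails typically, and by as much as it can up to a constant factor. Some convex polyhedra with $n$ vertices must be cut into $\Omega(n)$ pieces before they unfold without overlap. The convex hull of $n$ random points in a ball has a net with probability at most $e^{-c\sqrt n}$, and its expected number of pieces is proportional to its expected number of faces. Deciding whether a convex polyhedron has a net is NP-hard. The proofs use no computer, and they include a short disproof of the conjecture itself.

## 1. Introduction

An *edge unfolding* of a convex polyhedron $P$ consists of a set of cut edges and an isometric placement of each face in the plane. Two faces sharing an uncut edge must be matched along it and lie on opposite sides of it. The *pieces* are the classes of faces connected through uncut edges.

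Let $\nu(P)$ be the least number of pieces in an edge unfolding in which no two faces of one piece have a common interior point. We say that $P$ *has a net* if $\nu(P)=1$. Allowing faces to touch only strengthens our lower bounds.

**Previous work.** Dürer's problem, posed explicitly by Shephard [15], asks whether $\nu(P)=1$ always holds.

- Ghomi [9] proved that every convex polyhedron has a net after an affine stretching. O'Rourke [12] unfolded nearly flat, acutely triangulated convex caps, and recorded the folk conjecture that acuteness is unnecessary.
- Tarasov [16] and Barvinok and Ghomi [4] found counterexamples when edges are replaced by geodesic "pseudo-edges".
- In November 2026 Barish [3] refuted the conjecture by a computer-assisted proof. I know that work only through its report in MathWorld. I claim no priority for the existence of a counterexample, or of a nearly flat cap without a net.
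- The *fewest nets problem* [8, Open Problem 22.2], also raised in [12], asks how large $\nu$ can be. Pinciu [13] proved that $\nu$ is at most $3/8$ of the number of faces, and at most $4/11$ of it for simplicial polyhedra.

For non-convex polyhedra, examples needing many pieces [7] and NP-hardness [1] are known. I know of no previous unbounded lower bound, or hardness result, for convex polyhedra.

**Theorem 1.** *There are simplicial convex polyhedra with $n$ vertices and $\nu\ge n/97-O(\sqrt n)$. Hence the maximum of $\nu$ over convex polyhedra with $n$ vertices is $\Theta(n)$. There is one with $196$ vertices and no net.*

**Theorem 2.** *Let $K\subset\mathbb R^3$ be a convex body with $C^2$ boundary of positive Gaussian curvature. Let $K_n$ be the convex hull of $n$ independent uniform points of $K$. There is $c=c(K)>0$ such that, for all large $n$,*
$$\Pr\big[\nu(K_n)\le c\sqrt n\,\big]\le e^{-c\sqrt n}.$$

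The expected number of faces of $K_n$ is $\Theta(\sqrt n)$ [2], so $\mathbb E\,\nu(K_n)=\Theta(\sqrt n)$. Schevon and O'Rourke conjectured that a *random* unfolding of a random convex polyhedron overlaps with probability tending to one (see [5]). In the model of Theorem 2, with high probability *every* one-piece unfolding overlaps.

**Theorem 3.** *It is NP-hard to decide whether a simplicial convex polyhedron, given by rational vertex coordinates, has a net.*

**Method.** Section 2 proves a quantitative form of Tarasov's necessary condition for unfolding a nearly flat surface [16, 4]. It is related to O'Rourke's radial monotonicity [11]. The main new ingredient is Section 3, which constructs a convex cap in which every cut forest of true edges violates this condition. The counting in Section 4 follows the idea of [6, 4, 7]. Planting a configuration in many disjoint caps, as in Section 5, is a standard device for random polytopes [14].

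## 2. Nearly flat surfaces

Identify the plane with $\mathbb C$, with its real inner product $\langle\cdot,\cdot\rangle$.

A *roof* is a continuous function $f$ on a triangulated triangle $\Delta$ that is affine on each face and strictly convex across each interior edge. Thus $f$ is convex, and the plane of each face of its graph passes strictly below all other vertices. The *mass* $m_v>0$ of an interior vertex $v$ is the area of the convex polygon spanned by the gradients of $f$ on the faces at $v$.

Except in the grid of Section 4, the only boundary vertices will be the three corners of $\Delta$, called *roots*.

A *drainage* assigns to each interior vertex $v$ a neighbour $p(v)$, its *parent*, so that iterating $p$ always leads to a root. Roots have no parent. The terms *child*, *descendant* and *leaf* have their usual meaning, and a vertex is not its own descendant. Let $D(v)$ consist of $v$ and its descendants, and put
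$$\Omega(v)=\sum_{u\in D(v)}m_u\,\langle v-u,\;p(v)-v\rangle .$$
A drainage is *admissible* if $\Omega(v)\ge0$ for every interior $v$. A **trap** is a roof with no admissible drainage. Being a trap is preserved by similarities of the plane, by multiplying $f$ by a positive constant, and by adding an affine function.

Cut the graph of $\varepsilon f$ along the edges $vp(v)$ of a drainage. The uncut interior edges form a spanning tree of the dual graph on the faces. So the cut surface has a development in the plane, unique up to isometry. For a face $F$ of $\Delta$, let $\varphi_F:F\to\mathbb C$ be the lift to the graph followed by this development.

Let $\Lambda\ge10$. A roof has *size at most $\Lambda$* if:

- its number of vertices, the diameter of $\Delta$, and $|\nabla f|$ are at most $\Lambda$;
- every vertex is at distance at least $1/\Lambda$ from every edge not containing it.

We write $\tilde O(t)$ for a quantity bounded by $\Lambda^ct$, with $c$ an absolute constant. We call $\varepsilon$ *small* if $0<\varepsilon\le\Lambda^{-c_0}$ for a sufficiently large absolute constant $c_0$.

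**Lemma 4.** *For a roof of size at most $\Lambda$ and small $\varepsilon$, the development can be positioned so that*
$$\varphi_F(x)=x+\tilde O(\varepsilon^2)\qquad(x\in F). \tag{1}$$
*If $F$ and $G$ are the faces to the left and right of the directed edge $vp(v)$, then for $y$ on this edge*
$$\varphi_F(y)-\varphi_G(y)=i\varepsilon^2\sum_{u\in D(v)}m_u(y-u)+\tilde O(\varepsilon^4). \tag{2}$$

*Proof.* Lifting changes each edge length, and hence each angle, by $\tilde O(\varepsilon^2)$. Place one face so that (1) holds on it. Errors add along paths in the dual tree, which have at most $2\Lambda$ steps. This gives (1).

The angle deficit $\kappa_v$ at $v$ is the area of its spherical image. The map from gradients $g$ to unit normals has Jacobian $(1+|g|^2)^{-3/2}$. Hence $\kappa_v=\varepsilon^2m_v+\tilde O(\varepsilon^4)$.

For a directed interior edge $vw$, let $g_{vw}$ be the orientation-preserving isometry carrying its copy in the developed right face to its copy in the developed left face. Then $g_{wv}=g_{vw}^{-1}$, and $g_{vw}$ is the identity if the edge is uncut.

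List the neighbours of $v$ counterclockwise as $w_1,\dots,w_d=p(v)$. Let $F_j$ be the face to the left of $vw_j$, with $F_0=F_d$. The maps
$$g_{w_1v}\cdots g_{w_jv}\,\varphi_{F_j}\qquad(0\le j\le d)$$
lay the faces side by side in a fan about $\varphi_{F_0}(v)$. The last is the first rotated through $2\pi-\kappa_v$. Therefore
$$g_{v\,p(v)}=\rho_v\,g_{w_1v}\cdots g_{w_{d-1}v},$$
where $\rho_v$ is the rotation through $\kappa_v$ about $\varphi_{F_0}(v)$.

The factor $g_{w_jv}$ is the identity unless $w_j$ is a child of $v$. By induction, $g_{v\,p(v)}$ is the product, in some order, of the $\rho_u$ with $u\in D(v)$. For $z$ within distance $1$ of $\Delta$,
$$\rho_u(z)=z+i\varepsilon^2m_u(z-u)+\tilde O(\varepsilon^4).$$
Composing these maps and evaluating at $\varphi_G(y)$ gives (2). ∎

**Lemma 5.** *If, in addition, $\Omega(v)\le-1/\Lambda$ for some $v$, then the development overlaps.*

*Proof.* Put $e=p(v)-v$ and $y=v+\Lambda^{-6}e$. The total mass is at most $\pi\Lambda^2$, so
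$$\sum_{u\in D(v)}m_u\langle y-u,e\rangle\le-\Lambda^{-1}+\pi\Lambda^{-2}\le-\tfrac1{2\Lambda}.$$
The left normal of the edge is $ie$. By (1) and (2), $\varphi_F(y)$ therefore lies strictly to the right of the copy of this edge in $\varphi_G(G)$.

It is also within $\tilde O(\varepsilon^2)$ of $\varphi_G(y)$, whose distance from the other two sides of $\varphi_G(G)$ is at least $\Lambda^{-O(1)}$. So $\varphi_F(y)$ is interior to $\varphi_G(G)$, and the two faces overlap. ∎

Call a triangulated disc in $\mathbb R^3$ with three boundary vertices *obstructed* if its development overlaps for every drainage. There are finitely many drainages, and masses depend continuously on the data. So Lemma 5 gives the following.

**Corollary 6.** *Let $f$ be a trap. If $\varepsilon>0$ is sufficiently small and the points $(x_v,h_v)$ are sufficiently close to the points $(v,f(v))$, then the surface with vertices $(x_v,\varepsilon h_v)$ is obstructed. The required closeness does not depend on $\varepsilon$.*

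## 3. Construction of a trap

To *stack* a point in a face is to join it to the three vertices of that face and lower $f$ there by $\delta>0$. For sufficiently small $\delta$ the result is a roof. As $\delta\to0$, the new mass tends to zero and the old masses tend to their previous values. So any finite sequence of stackings can be realized with arbitrarily small new masses and arbitrarily small changes to the old ones.

The following rule is immediate from the definition of $\Omega$, whatever the masses are.

> **Acute rule.** In an admissible drainage, if $v$ is not a leaf and $\angle uvw<90^\circ$ for every descendant $u$ of $v$, then $p(v)\ne w$.

We first show how to prevent a vertex from being a leaf.

**Lemma 7.** *Let $ABC$ be a face, with $A$ interior and $B,C$ roots. Let $\Gamma$ be a nonempty open convex cone with apex $A$, inside the angle $BAC$, all of whose directions make acute angles with $AB$ and $AC$. One can stack $15$ points in $\Gamma\cap ABC$ so that $A$ is not a leaf of any admissible drainage. This holds for all positive masses and any subdivision of the other faces.*

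*Proof.* **Construction.**

1. Stack a point $W\in\Gamma$ in $ABC$. Let $O$ be an open disc about $A$ that subtends an angle less than $90^\circ$ at $W$.

2. For each $Y\in\{B,C\}$, stack a point $L=L_Y\in\Gamma\cap O$ in the face $AWY$. Since $\angle WAY<90^\circ$, we can take $L$ so near $A$ that $\angle WLY<90^\circ$. Fix an open cone $\Gamma_L$ with apex $L$ and opening less than $90^\circ$ that contains $W$ and $Y$. Put $Q_L=\Gamma\cap O\cap\Gamma_L$.

3. For each such $L$ and each $X\in\{W,Y\}$, stack three points $R,T,S\in Q_L$ inside $ALX$, as follows.
   - The open set $Q_L$ contains the points of the open segment $LX$ near $L$. Stack $R$ in $ALX$ so near one of them that $\angle LRX>90^\circ$.
   - The circle with centre $X$ through $R$ then enters the face $LRX$ at $R$. Stack $T$ in that face, on this circle and near $R$.
   - Stack $S$ in the face $LRT$, near the midpoint of $RT$.

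The triangle $RTX$ is isosceles with apex $X$. So if $S$ is near enough to the midpoint,
$$\angle TRX,\quad\angle SRX,\quad\angle RTX,\quad\angle STX\quad\text{are acute.}\tag{3}$$
Call $J=\{R,T,S\}$ a *block*. Its outside neighbours are $A,L,X$, and $S$ is not adjacent to $X$. We have used $1+2(1+2\cdot3)=15$ points.

**Blocks.** Every admissible drainage has the following property.

> **(B)** If neither $A$ nor $L$ has its parent in $J$, then some vertex of $J$ has parent $A$ or $L$.

Suppose (B) fails. Then paths can leave $J$ only at $X$, so $X$ does not have its parent in $J$. Thus no outside vertex has its parent in $J$, and all descendants of vertices of $J$ lie in $J$.

The path from $S$ reaches $X$ by a last step from $R$ or $T$. That vertex is not a leaf, and its descendants are among the other two vertices of $J$. By (3), this contradicts the acute rule.

**Conclusion.** Suppose that $A$ is a leaf of an admissible drainage. Choose $Y\in\{B,C\}$ so that $p(A)$ is not in the interior of $AWY$, and let $L=L_Y$. One of the two blocks of $L$ does not contain $p(L)$. By (B), and because $A$ has no child, $L$ has a child in that block.

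We claim that every descendant of $L$ lies in $\Gamma_L$. Both blocks of $L$ lie there, and so does $W$. The path from any other descendant must enter the interior of $AWY$ from $W$. Then $W$ is not a leaf and $p(W)\in O$. But $A$ is a leaf and $B,C$ are roots, so the descendants of $W$ are among $A$ and the other fourteen stacked points. All of these lie in $O$, which contradicts the acute rule at $W$. The claim follows.

Every neighbour of $L$ other than $A$ also lies in $\Gamma_L$. The acute rule forces $p(L)=A$, a contradiction. ∎

**Proposition 8.** *There is a trap with $48$ interior vertices on an equilateral triangle, equal to $1$ on the boundary.*

*Proof.* Let $\omega=e^{2\pi i/3}$. With indices modulo $3$, put
$$U_j=\omega^j,\qquad A_j=\tfrac1{100}\,e^{-i\pi/18}\,\omega^j .$$
Lift the $U_j$ to height $1$ and the $A_j$ to height $0$, and take the lower convex hull. Each side of either triangle spans a face with the vertex of the other triangle that is extreme in the direction of that side's outer normal. So we obtain a roof on $U_0U_1U_2$ with faces
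$$A_0A_1A_2,\qquad A_jA_{j+1}U_j,\qquad A_jU_{j-1}U_j .$$
Call the $A_j$ the *core* vertices. The edges at $A_0$ have the following directions.

| Neighbour | $A_1$ | $A_2$ | $U_2$ | $U_0$ |
|---|---|---|---|---|
| Direction | $140^\circ$ | $200^\circ$ | within $1^\circ$ of $240^\circ$ | within $1^\circ$ of $360^\circ$ |

Let $\Gamma_0$ be the cone at $A_0$ of directions strictly between $275^\circ$ and $285^\circ$. Each of these directions makes an acute angle with the edges to $A_2$, $U_2$ and $U_0$. Put $\Gamma_j=\omega^j\Gamma_0$.

Apply Lemma 7 to each face $A_jU_{j-1}U_j$ with the cone $\Gamma_j$. The core triangle is acute. So we can make the total mass $\mu$ of the non-core interior vertices small enough that
$$m_{A_j}\langle A_{j+1}-A_j,\;A_{j+2}-A_{j+1}\rangle+3\mu<0\qquad(j=0,1,2).\tag{4}$$

Suppose there is an admissible drainage. We first show:

> (∗) If $A_j$ has no child in the core, then $p(A_j)=A_{j+1}$.

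By Lemma 7, $A_j$ is not a leaf. If it has no child in the core, all its descendants are inside $A_jU_{j-1}U_j$, hence in $\Gamma_j$. The acute rule excludes $A_{j-1}$, $U_{j-1}$, $U_j$ and all points of $\Gamma_j$ as its parent. This proves (∗).

A drainage has no cycles, so some core vertex, say $A_0$, has no child in the core. Then $p(A_0)=A_1$. If $p(A_1)\neq A_2$, then $A_2$ has no child in the core, and (∗) gives $p(A_2)=A_0$, contrary to the choice of $A_0$. Hence $p(A_1)=A_2$.

The only core descendant of $A_1$ is therefore $A_0$. Since $\Delta$ has diameter $\sqrt3$, the other descendants contribute at most $3\mu$ to $\Omega(A_1)$. By (4), $\Omega(A_1)<0$, a contradiction. ∎

With Corollary 6, this gives arbitrarily flat convex caps with no edge unfolding in the sense of [12]. So the acuteness hypothesis there cannot be dropped.

## 4. The number of pieces

**Lemma 9.** *Suppose the boundary of a convex polyhedron $P$ contains $t\ge1$ obstructed discs, made of faces of $P$ and with disjoint interiors. If they have $z$ distinct corners in total, then $\nu(P)\ge t-z+2$.*

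*Proof.* Take a non-overlapping unfolding with $k$ pieces. By declaring more edges cut, without moving faces or changing the pieces, we may assume that the uncut edges form a forest with $k$ components in the dual graph. Adding $k-1$ edges makes this forest a spanning tree. By planar duality, the cut edges consist of a spanning tree $\tau$ of the graph of $P$ and $k-1$ extra edges.

Call a disc *crossed* if a path of $\tau$ joins two of its corners through its interior. Choose one such path in each crossed disc. These paths are edge-disjoint and $\tau$ has no cycle, so they define a forest on the $z$ corners. Hence at most $z-1$ discs are crossed. At most $k-1$ discs have an extra edge as an interior edge.

In any remaining disc, the cut interior edges form a forest joining each interior vertex to exactly one corner. This is a drainage. The faces of that disc then lie in one piece and overlap, which is impossible. So $t\le(z-1)+(k-1)$. ∎

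**The capped tetrahedron.** Let $f$ be a roof on $U_0U_1U_2$ equal to $1$ on the boundary. Draw its triangulation on each face of a regular tetrahedron with faces congruent to $U_0U_1U_2$. Move each vertex $v$ along the outer normal by $\varepsilon(1-f(v))$.

For small $\varepsilon$, the resulting triangles are the faces of a convex polyhedron $P(f,\varepsilon)$. Indeed, the plane of each triangle has the other vertices of its own cap strictly on its inner side, because $f$ is a roof. The remaining vertices are on the inner side at distance at least $\Lambda^{-O(1)}$ when $\varepsilon=0$, and these distances change by $\tilde O(\varepsilon)$.

*Proof of Theorem 1.* Let $f$ be the trap of Proposition 8. Then $P(f,\varepsilon)$ has $4\cdot48+4=196$ vertices. For sufficiently small $\varepsilon$, Lemma 9 with $t=z=4$ gives $\nu\ge2$.

Next divide an equilateral triangle into a grid of $k^2$ equilateral cells, with $(k+1)(k+2)/2$ grid points. Interpolating $|x|^2$ linearly on the cells gives a roof. On each cell add $\delta$ times a copy of $f-1$, transported by a similarity. For sufficiently small $\delta>0$ the result is a roof $f_k$, and its restriction to every cell is a trap. It has
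$$n_k=48k^2+\tfrac12(k+1)(k+2)=\tfrac{97}2k^2+O(k)$$
vertices.

Perturb the vertices of the graph of $\varepsilon f_k$ into general position and take their convex hull. For sufficiently small $\varepsilon$ and a sufficiently small perturbation, all triangles of the graph remain faces and all $k^2$ cells are obstructed. Lemma 9 gives
$$\nu\ge k^2-\tfrac12(k+1)(k+2)+2=\tfrac12(k-1)(k-2).$$

Given $n$, take the largest $k$ with $n_k\le n$. Add $n-n_k$ vertices one at a time, each just beyond a face outside the grid. The grid faces are unaffected, so $\nu\ge n/97-O(\sqrt n)$. Finally, $\nu$ never exceeds the number of faces, which is at most $2n-4$. ∎

## 5. Random polyhedra

*Proof of Theorem 2.* By Blaschke's rolling theorem there are $0<a<b$ such that, at each $y\in\partial K$, the body $K$ contains the tangent ball of radius $a$ and lies in the tangent ball of radius $b$.

**Caps.** Put $r=n^{-1/4}$. At $y\in\partial K$ choose orthonormal coordinates with origin $y$ and third axis along the inner normal. Give the point $(rx,r^2z)$ the *scaled coordinates* $(x,z)\in\mathbb R^2\times\mathbb R$. True volume is $1/n$ times scaled volume. For large $n$, the two tangent balls give, in scaled coordinates,
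$$Z:=\{|x|^2<a/2,\ \tfrac12<z<2\}\ \subset\ K\ \subset\ \{z\ge|x|^2/(2b)\}.$$
The cap $C_y=K\cap\{z\le2\}$ lies over the disc $|x|\le2\sqrt b$. It has true volume at most $8\pi b/n$ and true diameter $O(r)$. So we can choose $N\ge c_1\sqrt n$ points $y$ whose caps are pairwise disjoint.

**The configuration.** The roof $f_4$ of Section 4 has $16$ trap cells and $15$ grid points. Shrink its domain into $|x|^2<a/2$. Then replace it by $1+\delta f_4$, with $\delta$ so small that each of its affine pieces $\ell$ satisfies
$$\tfrac12<\ell(x)<2\qquad\text{for }|x|\le2\sqrt b.\tag{5}$$

Choose disjoint balls $B_v\subset Z$ about the vertices of its graph, independent of $n$ and $y$. Make them so small that the following hold for any choice of one point from each ball:

- the plane $z=\ell(x)$ of each triangle satisfies (5) and passes strictly below the other chosen points;
- the closeness hypothesis of Corollary 6 holds for all $16$ cells.

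Let $E_y$ be the event that, in scaled coordinates at $y$, the sample has exactly one point in each $B_v$ and no other point in $C_y$.

On $E_y$, all the triangles are faces of the convex hull of the sample. To see this, let $(x,z)$ be a sample point outside $C_y$. If $|x|\le2\sqrt b$, then $z>2>\ell(x)$. Otherwise put $s=|x|/(2\sqrt b)>1$. Then
$$\ell(x)=s\,\ell(x/s)-(s-1)\ell(0)<2s<2s^2\le z .$$

If the points in the balls have scaled coordinates $(x_v,h_v)$, the true surface they span is similar to the one with vertices $(x_v,rh_v)$. By Corollary 6 with $\varepsilon=r$, its $16$ cells are obstructed for large $n$. So if $M\ge1$ of the events $E_y$ occur, Lemma 9 gives
$$\nu\ge16M-15M+2>M .$$

**Probability.** First let the sample be a Poisson process in $K$ of intensity $n/V$, where $V=\operatorname{vol}K$. The $N$ events are independent. Each has probability at least
$$q=e^{-8\pi b/V}\prod_v\frac{\operatorname{vol}B_v}{V}>0,$$
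where $\operatorname{vol}B_v$ is scaled volume. Chernoff's bound gives $\Pr[M\le qN/2]\le e^{-qN/8}$.

The process has exactly $n$ points with probability $e^{-n}n^n/n!\ge1/(e\sqrt n)$. Conditioned on that event, it consists of $n$ independent uniform points. Hence
$$\Pr[\nu(K_n)\le qN/2]\le e\sqrt n\;e^{-qN/8}.$$
Since $N\ge c_1\sqrt n$, the theorem follows. ∎

## 6. NP-hardness

We reduce from the NP-complete problem PARTITION [10]: given positive integers $a_1,\dots,a_n$ with sum $2b$, decide whether some subset has sum $b$. We modify the blocks so that they have property (B) when the answer is no, and can be unfolded when it is yes. Below, "poly" means a polynomial in the input length.

### 6.1 The polyhedron

Repeat the construction of Section 3 with two changes.

First, take $W$ so near $A$ that $\angle AWB>90^\circ$. Take $O$ so small that also
$$\angle uWB>90^\circ\qquad(u\in O).\tag{6}$$

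Second, in each block let $S$ be the point with $\angle SRX=\angle STX=90^\circ$. As $T\to R$ along the circle, the angles of $RST$ at $R$ and $T$ tend to zero, while those of $LRT$ do not. So for $T$ near $R$, the point $S$ lies in the face $LRT$ and in $Q_L$.

Call the points of $\mathbb Q(\omega)$ *rational*. Apart from the right angles defining $S$, we need only strict inequalities, and $S$ is rational if $R,T,X$ are. So we may take all vertices and heights rational. This gives a fixed roof $f_0$ satisfying (4).

In each block use affine coordinates $(x,y)$ with $R=(-1,0)$, $T=(1,0)$ and $S=(0,1)$. The affine function $u\mapsto\langle R-u,X-R\rangle$ vanishes on the line $RS$ and is negative at $T$. The same holds with $R$ and $T$ exchanged. So these two functions are positive multiples of
$$\sigma_R=y-x-1,\qquad\sigma_T=y+x-1 .$$

Fix rational points $H_R$ in the face $LRS$ and $H_T$ in the face $LTS$, near the midpoints of $RS$ and $TS$ respectively. Take them near enough that they lie in $Q_L$, the angles $\angle TRH_R$ and $\angle RTH_T$ are acute, and
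$$\sigma_R(H_R)>0>\sigma_T(H_R),\qquad\sigma_T(H_T)>0>\sigma_R(H_T).$$

Put $y_j=j/(n+1)$ and $I_j=(0,y_j)$, so that $I_{n+1}=S$. For numbers $0=s_0<s_1<\dots<s_n$, define $t_0=0$ and $t_j=t_{j-1}+(s_j-s_{j-1})/y_j$. On the triangle $RST$ let
$$g=\max_{0\le j\le n}\big(t_jy-s_j(1-|x|)\big).$$
Term $j$ exceeds term $j-1$ exactly when $y>y_j(1-|x|)$. So $g$ is a roof with faces $RTI_1$, $RI_jI_{j+1}$ and $TI_jI_{j+1}$, for $1\le j\le n$. Its gradients at $I_j$ are $(\pm s_{j-1},t_{j-1})$ and $(\pm s_j,t_j)$. They span area $(s_j^2-s_{j-1}^2)/y_j$.

The function $g-g(S)y$ vanishes on the boundary of $RST$. In every block, add $\delta(g-g(S)y)$ to $f_0$ on $RST$, and stack $H_R$ and $H_T$ with depths $\delta\eta_R$ and $\delta\eta_T$. Call the result $f$. Then
$$m_{I_j}=\theta\,(s_j^2-s_{j-1}^2)/y_j,$$
where $\theta$ is $\delta^2$ times a positive constant depending only on the block. The masses of $H_R$ and $H_T$ are fixed positive multiples of $\theta\eta_R^2$ and $\theta\eta_T^2$.

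By approximating square roots, we can compute rational $s_j,\eta_R,\eta_T$ in polynomial time so that
$$\Big|\frac{m_{I_j}(1-y_j)}\theta-a_j\Big|<\frac1{8n},\qquad\Big|\frac{m_{H_R}\sigma_R(H_R)}\theta-\Big(b+\frac12\Big)\Big|<\frac18,\tag{7}$$
and likewise for $H_T$. Choose $\delta=2^{-\mathrm{poly}}$ so small that $f$ is a roof satisfying (4). A block is now
$$J=\{R,T,S,H_R,H_T,I_1,\dots,I_n\}\subset Q_L .$$
Its outside neighbours are still $A,L,X$, and only $R$ and $T$ are adjacent to $X$.

All data of $f$ are rational of polynomial bit size. Inner products of rational vectors are rational, and all masses are rational multiples of one fixed constant. So for a suitable $\Lambda=2^{\mathrm{poly}}$, the roof has size at most $\Lambda$, and every nonzero $\Omega(v)$ of every drainage has absolute value at least $1/\Lambda$.

The reduction outputs a similar copy of $P(f,\varepsilon)$ for a small $\varepsilon=2^{-\mathrm{poly}}$. Build it on alternate vertices of the cube $[-1,1]^3$, choosing $\varepsilon$ so that the displacements are rational multiples of the integer face normals. Its coordinates are then rational of polynomial size.

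### 6.2 If there is no partition, there is no net

We check (B). Suppose it fails in an admissible drainage. As before, no path enters $J$, and all paths leave $J$ at $X$. Split $J$ into $J_R$ and $J_T$ according to the last vertex before $X$.

If $J_R$ is nonempty, then $p(R)=X$ and $J_R=D(R)$. So in all cases
$$\sum_{u\in J_R}m_u\sigma_R(u)\ge0 .$$
The only vertex of $J$ with $\sigma_R>0$ is $H_R$, and $\sigma_R(I_j)=-(1-y_j)$. By (7), the integers $a_j$ with $I_j\in J_R$ sum to less than $b+3/4$, hence to at most $b$. The same holds for $J_T$. This gives a partition, a contradiction.

The proofs of Lemma 7 and Proposition 8 use only (B), the location and outside neighbours of the blocks, and (4). So $f$ is a trap. By Lemmas 5 and 9, $P(f,\varepsilon)$ has no net.

### 6.3 If there is a partition, there is a net

Use the following drainage in all four caps.

- Send $I_1,\dots,I_n$ to $R$ or $T$ according to the partition.
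- Send $S$ and $H_R$ to $R$, and $H_T$ to $T$. Send $R$ and $T$ to $X$.
- Send $W$ to $B$, each $L_Y$ to $Y$, and each $A_j$ to $U_j$.

The only interior vertices that are not leaves are the copies of $R$, $T$ and $W$. At these, $\Omega>0$ by (7) and (6).

Also cut the three edges of the tetrahedron at one of its vertices. There is one piece. At $\varepsilon=0$ it is a large triangle made of four copies of $\Delta$, with all roots on its boundary. Formulas (1) and (2) hold throughout this large triangle. We show that no two of its faces $F,G$ overlap.

**Disjoint faces** remain disjoint, by (1).

**Faces joined around a common vertex through uncut edges** do not overlap, since the total angle there is less than $2\pi$. This covers faces sharing an uncut edge, or the cut edge from a leaf.

**Faces sharing the cut edge from a non-leaf $v$.** Since $\Omega(v)>0$, formula (2) places both endpoints of the left copy of the edge strictly to the left of the right copy. With (1), this shows that the line through the right copy separates the faces.

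**Faces sharing only a vertex $v$.** List the faces at $v$ counterclockwise, starting from the parent edge, or from the boundary if $v$ is a root. Suppose $F$ precedes $G$. Let $\mathcal I$ be the set of children of $v$ whose edges lie between them. We may assume $\mathcal I\ne\emptyset$. Summing (2) gives
$$\varphi_G(v)-\varphi_F(v)=i\varepsilon^2q+\tilde O(\varepsilon^4),\qquad q=\sum_{c\in\mathcal I}q_c,\qquad q_c=\sum_{u\in D(c)}m_u(u-v).\tag{8}$$

We claim that $\langle q,c-v\rangle>0$ for some $c\in\mathcal I$, and that at least one of the following holds:

(a) the angle from the start of $F$ to the end of $G$ is at most $\pi$;

(b) $v$ is interior and $\langle q,p(v)-v\rangle<0$.

There are three cases.

- *$v=W$.* All descendants lie in $O$, so any $c\in\mathcal I$ will do. Condition (b) follows from (6).
- *$v=R$, and symmetrically $v=T$.* The children are leaves in the acute angle $TRH_R$, so any $c\in\mathcal I$ will do. If $H_R\in\mathcal I$, then (7) gives (b). Otherwise both faces lie in the angle $XRH_R$, which gives (a).
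- *$v$ is a root.* Then (a) holds. Measure arguments from the boundary, so that all $c-v$ and $q_c$ have arguments in $(0,\pi)$. Each subtree lies in one cap, so $q_c$ is within $60^\circ$ of $c-v$. If $\arg q\le\pi/2$, choose $c$ with $\arg q_c\le\arg q$. Then $0<\arg(c-v)<\arg q+\pi/3$, so $\langle q,c-v\rangle>0$. The case $\arg q\ge\pi/2$ is symmetric.

This proves the claim. Let $C_F$ and $C_G$ be the closed cones spanned by $F-v$ and $G-v$. The claim implies that $C_G+iq$ is disjoint from $C_F$:

- In case (a), the line spanned by $c-v$ separates the cones, and $iq$ points strictly to the side of $C_G$.
- In case (b), the rays along $c-v$ and $p(v)-v$ form a graph over the axis $\mathbb Rq$. Taking $iq$ as upward, $C_G$ lies on or above this graph and $C_F$ lies on or below it.

Since $C_F\cap C_G=\{0\}$, the closed convex cone $C_F-C_G$ is pointed, and we have shown that it omits $iq$. So there is a linear functional $\lambda$ that is negative on the two edge vectors of $F$ at $v$, positive on those of $G$, and positive on $iq$.

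Multiplication by $i\sqrt3$ preserves rational vectors. Thus, up to fixed positive factors, these five strict inequalities have rational coefficients of polynomial size. If the polynomial defining $\Lambda$ is large enough, they have a solution $\lambda$ of norm one with margin at least $1/\Lambda$.

For small $\varepsilon$, (1) and (8) now give
$$\max_{\varphi_F(F)}\lambda=\lambda(\varphi_F(v))<\lambda(\varphi_G(v))=\min_{\varphi_G(G)}\lambda .$$
So the faces are disjoint, and the unfolding is a net. This proves Theorem 3. ∎

## 7. What remains open

The constant in Theorem 2 is extremely small, so the theorem says nothing about polyhedra of the sizes used in experiments. It also does not cover points chosen *on* a sphere. O'Rourke's conjecture [11] that polyhedra inscribed in a sphere have nets is not addressed here.

For simplicial polyhedra, the worst-case asymptotic ratio of pieces to faces lies between $1/194$ and Pinciu's $4/11$. Theorem 3 gives weak NP-hardness, and I do not know whether the problem is strongly NP-hard.
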